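\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{theo}[lem]{Theorem}
\newcommand{\Pf}{\noindent{\em Proof.} }
\newcommand{\qed}{\hspace*{\fill}\rule{3mm}{3mm}\medskip}
\newcommand{\n}{\mathfrak n}
\newcommand{\E}{\mathbf E}
\newcommand{\PP}{\mathbf P}
\newcommand{\R}{\mathbf R}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}
\title{On the Weighted Orbit Volume and the Asymptotic Solitons of Type III Ricci Flows}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

The reduced volume of Perelman [P] is monotone along the Ricci flow, and it is constant only on gradient shrinking solitons. Detailed proofs of these two facts were given by Ye [Y, Theorems 4.5 and 4.9]. They are the reason why rescaled limits of the Ricci flow are solitons, both for $\kappa$-solutions [P] and at Type I singularities [N], [EMT]. At infinite time, the corresponding problem concerns the Type III solutions of Hamilton [H], which exist for all $t>0$ and satisfy $|Rm|\le A/t$. The expected limits of $g(t)/t$ are {\it expanding solitons}, i.e.\ metrics for which there is a vector field $X$, not necessarily a gradient, with
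\begin{equation}\label{soliton}
Ric+\tfrac12 g+\tfrac12L_Xg=0 .
\end{equation}
Feldman, Ilmanen and Ni [FIN] found forward versions of the reduced volume and the entropy, which settle the noncollapsed case. In general, however, $g(t)/t$ collapses and these quantities degenerate. Lott [L1] showed that blow-down limits still exist on local covers. The question arising from his work is whether one obtains expanding solitons in this way.

In this paper we answer this question on closed manifolds of every dimension, with no assumption on the volume, the diameter or the nature of the collapsing. We prove the following.
\begin{itemize}
\item If the time is sampled logarithmically and the base point is sampled by a conjugate heat flow, then almost every blow-down limit of a Type III solution is an expanding soliton (Theorem \ref{main}).
\item Unless the manifold is diffeomorphic to a flat manifold, every Type III solution on it has a nonflat expanding soliton as a blow-down limit (Theorem \ref{nonflat}).
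\item If the diameter is $O(\sqrt t)$, then along a set of times of logarithmic density one, all blow-down limits at all base points are expanding solitons. Their Ricci eigenvalues are constant and belong to a finite set of rational numbers depending only on the dimension (Theorem \ref{diameter}).
\end{itemize}
We do not prove that every sequence of times leads to a soliton, and the Type III bound is assumed throughout.

The closest earlier result is due to Lott [L2], who proved convergence to a homogeneous expanding soliton in dimension three when the diameter is $O(\sqrt t)$. (In that dimension the Type III bound is automatic by [Ba].) His tool is an entropy for flows with a locally free abelian symmetry and a compact orbit space. B\"ohm and Lafuente [BL1] treated homogeneous solutions, and Gindi and Streets [GS] treated special cases of nilpotent symmetry. Expanding solitons with nilpotent symmetry are studied in [LT]. To our knowledge, the general case was open in dimensions $n\ge4$, even under the diameter bound.

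The paper is arranged as follows. In Section 2 we attach to a nilpotent algebra of Killing fields a function $v$, the logarithm of a weighted volume of the orbits. We show that $v$ is a subsolution of the heat equation along the Ricci flow (Proposition \ref{bochner}) and analyze the equality case (Theorem \ref{rigidity}). The weights come from Lauret's stratification [La]. The function $v$ is a version of the $\beta$-volume of B\"ohm and Lafuente, and the formula for its Laplacian is modelled on their work on Einstein manifolds [BL2].

Without a diameter bound, the dimension and the algebra of the collapsing directions vary in space and time, so there is no function $v$ on the manifold itself. In Section 3 we use instead the number of short geodesic loops to renormalize the entropy of [FIN]. In Section 4 we pass to a probability distribution on blow-down limits, with respect to which one can integrate by parts. This device is borrowed from Benjamini and Schramm [BS], see also [AB]. In Section 5 we show that the two ingredients add up to a sum of nonnegative terms with nonpositive mean, and we derive the three theorems.

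\section{Basic Properties of the Weighted Orbit Volume}

Let $\n$ be a real nilpotent Lie algebra of dimension $k\ge0$. For a basis $\xi_1,\dots,\xi_k$ we write $[\xi_p,\xi_q]=\sum_i c^i_{pq}\xi_i$.\\

\noindent{\bf Definition 1} A basis and real {\it weights} $d_1,\dots,d_k$ determine the filtration $\n^a=\operatorname{span}\{\xi_i:d_i\ge a\}$, and the basis is said to be {\it adapted} to it. The filtration is {\it admissible} if $[\n^a,\n^b]\subset\n^{a+b}$ for all $a,b$. Equivalently, $d_i\ge d_p+d_q$ whenever $c^i_{pq}\ne0$.

\begin{lem}\label{weights}
Exactly one admissible filtration minimizes $\sum(d_i-1)^2$. Its weights are positive and rational, only finitely many weights occur for each $k$, and
\begin{equation}\label{projection}
\sum d_i^2=\sum d_i,\qquad k-\sum d_i=\sum(d_i-1)^2 .
\end{equation}
Each automorphism $\alpha$ of $\n$ preserves this filtration, and the induced maps $\alpha_a$ on $\n^a/\n^{>a}$ satisfy
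\begin{equation}\label{character}
\sum_a(a-1)\log|\det\alpha_a|=0 .
\end{equation}
\end{lem}
\Pf For a fixed basis, the admissible weights form a rational polyhedral cone, and only finitely many cones occur. Hence a minimizer exists. It is the point closest to ${\bf 1}=(1,\dots,1)$ in one of these cones, which gives rationality and finiteness. Any two filtrations have a common adapted basis, so strict convexity gives uniqueness. Scaling $d$ gives (\ref{projection}).

By uniqueness, automorphisms preserve the filtration. The hyperbolic part in the Jordan decomposition of $\alpha$ is $e^\delta$ for a diagonalizable derivation $\delta$. Choose an adapted basis of eigenvectors of $\delta$, with eigenvalues $\delta_i$. The weights $d_i+\sigma\delta_i$ are admissible for all real $\sigma$. Thus $\sum(d_i-1)\delta_i=0$, which is (\ref{character}).

If $\n$ is abelian, then $d={\bf 1}$. Otherwise we use the following result of Lauret [La, Section 2]. For a basis of $\n$, let $\beta$ be the shortest vector in the convex hull of $\{{\bf e}_i-{\bf e}_p-{\bf e}_q:c^i_{pq}\neq0\}\subset\R^k$. If the basis maximizes $|\beta|$, then all entries of $\beta+|\beta|^2{\bf 1}$ are positive. Now the point of the admissible cone closest to ${\bf 1}$ is ${\bf 1}+\beta/|\beta|^2$, at distance $1/|\beta|$. Hence the minimizing weights are positive.\qed

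From now on we always use this filtration, and we order adapted bases so that $d_1\ge\dots\ge d_k>d_{k+1}:=0$. Suppose that $\n$ consists of Killing fields on a connected real analytic Riemannian manifold $(U^n,g)$, which need not be complete. A point $x$ is {\it regular} if no nonzero element of $\n$ vanishes at $x$.

\begin{lem}\label{regular}
The regular points form an open set of full measure.
\end{lem}
\Pf Choose $x$ near which the dimension of the orbits is constant, and let $\xi\in\n$ vanish at $x$. Then $\operatorname{ad}\xi$ is skew-symmetric for the norm $|\eta(x)|^2+|\nabla\eta(x)|^2$ on $\n$. Being nilpotent, it is zero. Hence $\nabla_\eta\xi=0$ at $x$ for all $\eta\in\n$. If $X,Y$ are fields normal to the orbits, then $\la\nabla_X\xi,Y\ra=-\la\xi,\nabla_XY\ra=0$ at $x$. Since $\nabla\xi$ is skew-symmetric, we get $\nabla\xi(x)=0$, so $\xi=0$. Thus the analytic function $|\xi_1\wedge\dots\wedge\xi_k|^2$ is not identically zero.\qed

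\noindent{\bf Definition 2} Fix an adapted basis. On the regular set, put $w_j=|\xi_1\wedge\dots\wedge\xi_j|$, and let $\Pi_j$ be the orthogonal projection onto the span of $\xi_1,\dots,\xi_j$. We set
\begin{equation}\label{defv}
v=\sum_{j=1}^k(d_j-d_{j+1})\log w_j,\qquad D=\sum_{j=1}^k(d_j-d_{j+1})\Pi_j ,
\end{equation}
and call $e^v$ the {\it weighted orbit volume}.\\

Only indices with $d_j>d_{j+1}$ contribute, and for these $\xi_1,\dots,\xi_j$ span an ideal. Another adapted basis gives the same $D$ and changes $v$ by a constant. The tensor $D$ is $\n$-invariant and has the eigenvalues $d_1,\dots,d_k,0,\dots,0$. By (\ref{projection}),
\begin{equation}\label{trace}
|D|^2=\tr D\le k\le n .
\end{equation}

\begin{lem}\label{first}
We have $\dv D=-\nabla v$. If $f$ is an $\n$-invariant function, then $\la\nabla^2f,D\ra=\la\nabla f,\nabla v\ra$. If $g(t)$ is an $\n$-invariant Ricci flow, then $\partial_tv=-\la Ric,D\ra$.
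\end{lem}
\Pf It suffices to treat $\log w_j$ and $\Pi_j$ for one of the above ideals. The ideal is unimodular, so $w_j$ is constant on its orbits, and their mean curvature vector is $-\nabla\log w_j$. Moreover $\la\nabla_XX,\xi_i\ra=0$ for $i\le j$ and fields $X$ normal to these orbits. This gives the first two formulas. The third follows by differentiating the Gram determinant.\qed

\begin{prop}\label{bochner}
At a regular point, choose the adapted basis to be orthonormal. Let $h_{ip}$ be the component of $\nabla_{\xi_i}\xi_p$ normal to the $\n$-orbit, and let $A^i$ be the restriction of the 2-form $\nabla\xi_i$ to the normal space. Then $\Delta v+\la Ric,D\ra=Q$, where
\begin{equation}\label{Q}
Q=\frac14\sum_{i,p,q}(d_i-d_p-d_q)(c^i_{pq})^2+2\sum_{i<p}(d_i-d_p)|h_{ip}|^2+\sum_id_i|A^i|^2 .
\end{equation}
Each term of $Q$ is nonnegative. In particular, $(\partial_t-\Delta)v=-Q\le0$ along an $\n$-invariant Ricci flow.
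\end{prop}
\Pf Let $d_j>d_{j+1}$. The Bochner formula for Killing fields yields
$$\Delta\log w_j+\la Ric,\Pi_j\ra=\sum_{i\le j}|\nabla\xi_i|^2-\frac12\sum_{i,q\le j}|\nabla\la\xi_i,\xi_q\ra|^2 .$$
For a normal vector $X$ we have $X\la\xi_i,\xi_q\ra=-2\la h_{iq},X\ra$. So the components involving a normal direction contribute $2\sum_{i\le j<p}|h_{ip}|^2+\sum_{i\le j}|A^i|^2$. For the remaining components we use
$$2\la\nabla_{\xi_p}\xi_i,\xi_q\ra=c^q_{pi}+c^i_{pq}+c^p_{iq},\qquad \xi_p\la\xi_i,\xi_q\ra=c^q_{pi}+c^i_{pq},$$
together with the ideal property. The terms in which exactly one of $p,q$ exceeds $j$ cancel. Those with $p,q>j$ give $\frac14\sum(c^i_{pq})^2$. Those with $p,q\le j$ give $-\frac14\sum(c^i_{pq})^2$, because $\sum_{i,q\le j}c^q_{pi}c^i_{pq}=0$ by nilpotency.

Now multiply by $d_j-d_{j+1}$ and sum over $j$. The coefficient of $\frac14(c^i_{pq})^2$ becomes $(d_i-\max\{d_p,d_q\})-\min\{d_p,d_q\}$, and we obtain (\ref{Q}).\qed

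\begin{theo}\label{rigidity}
Let $U$ be simply connected and let $f$ be a smooth $\n$-invariant function on $U$. Assume that on the regular set
\begin{equation}\label{equality}
Q=0,\qquad Ric+\nabla^2f=\tfrac12(D-g).
\end{equation}
Then every point is regular. For each $x\in U$ there is a vector field $Y$ on $U$ with $L_Yg=2D$, $Y(x)=0$ and $\nabla Y(x)=D$. Consequently, $g$ satisfies (\ref{soliton}) with $X=\nabla f-\frac12Y$.
\end{theo}
\Pf By (\ref{equality}), $D$ extends smoothly to $U$. Its eigenvalues are constant, so its rank is $k$. Let $W$ be the normal space of the orbit at a point $x$. The regular set is dense and invariant, hence $\exp_xa$ is regular for a dense set of small $a\in W$. The geodesic $\exp_x(\sigma a)$ stays perpendicular to all elements of $\n$, so $D$ annihilates its velocity at $\exp_xa$. Letting $a\to0$ we find $W\subset\ker D$. Thus $\dim W\le n-k$, and $x$ is regular.

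Since all $A^i$ vanish, the normal distribution is integrable. Let $\Sigma$ be a small leaf through $x$. At each point of $\Sigma$, evaluation turns $g$ into an inner product on $\n$ and $D$ into an endomorphism $\delta$ of $\n$. The eigenspaces of $\delta$ are the orthogonal complements of $\n^{>a}$ in $\n^a$. As $h_{ip}=0$ for $d_i\ne d_p$, the derivative of the inner product along $\Sigma$ is block diagonal with respect to these eigenspaces. Hence $\delta$ is constant on $\Sigma$. It is a derivation, because the first sum in (\ref{Q}) vanishes.

Let $\alpha_\sigma$ be the automorphisms of the local group of $\n$ with differential $e^{\sigma\delta}$. Near $x$, define a flow by $\gamma\cdot y\mapsto\alpha_\sigma(\gamma)\cdot y$ for $y\in\Sigma$, and let $Y$ be its generator. This flow normalizes $\n$, fixes $\Sigma$, and has differential $e^{\sigma D}$ along $\Sigma$. So $L_Yg$ is $\n$-invariant and equals $2D$ along $\Sigma$, hence near $x$.

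Thus $L_Yg=2D$ is solvable near every point. Two solutions differ by a Killing field, and local Killing fields of an analytic metric continue uniquely along all paths [No]. Therefore $Y$ extends to $U$.\qed

\section{Basic Properties of Blow-Down Limits I}

For the rest of the paper, $g(t)$, $t\in[0,\infty)$, is a solution of $\partial_tg=-2Ric$ on a closed connected manifold $M^n$ with $|Rm|\le A/t$. By [S], all derivatives of the curvature of $g(t)/t$ are bounded.

We fix any positive solution $u=e^{-f}$ of the conjugate heat equation $\partial_tu=-\Delta u+Ru$ on $M\times(0,\infty)$ with total mass one. Such solutions exist: prescribe constant values at times $T_j\to\infty$ and take a limit, using the Harnack inequality.\\

\noindent{\bf Notations} We write $dq_t$ for the volume form, and
$$d\nu_t=u\,dq_t,\quad S=Ric+\nabla^2f,\quad \Delta_f=\Delta-\nabla f\cdot\nabla,\quad \partial_f=\partial_t-\nabla f\cdot\nabla .$$
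The ball of radius $\rho$ about $0\in\R^n$ is $B_\rho$. Constants $C$ are independent of the point and the time.\\

A {\it frame} $e$ at $(x,t)$ is an orthonormal basis of $T_xM$ for $g(t)/t$. We put $\pi_e(a)=\exp_x^{g(t)}(\sum a_ie_i)$. Fix $r\in(0,10^{-3})$ so small that $1000r$ is below the curvature scale of all the metrics $g(t)/t$. Fix $\varepsilon_0\in(0,\frac12)$ so small that $g(ts)/(ts)$ and $g(t)/t$ are $1.1$-bi-Lipschitz for $|s-1|<\varepsilon_0$. On $B_{100r}\times(1-\varepsilon_0,1+\varepsilon_0)$ we set
$$g_e(s)=t^{-1}\pi_e^*g(ts),\qquad f_e(y,s)=f(\pi_e(y),ts)-f(x,t).$$
The Ricci flows $g_e$ form a precompact family in $C^\infty_{loc}$.\\

\noindent{\bf Definition 3} A {\it blow-down limit} is a smooth limit on $B_r$ of metrics $g_{e_j}(1)$, where $e_j$ is a frame at $(x_j,t_j)$ and $t_j\to\infty$.\\

This is the chart at the base point of the limit groupoid of [L1]. The limit metrics are real analytic by [K].

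Let $\Gamma_e$ be the set of smooth maps $\gamma:B_{20r}\to B_{100r}$ with $\pi_e\circ\gamma=\pi_e$ and $|\gamma(0)|<20r$. They correspond bijectively to the points of $\pi_e^{-1}(x)\cap B_{20r}$, and they preserve $g_e$ and $f_e$. Choose a smooth nonincreasing function $\chi$ which equals $1$ on $(-\infty,1]$ and $0$ on $[4,\infty)$. We count the short geodesic loops by
$$N(x,t)=\sum_{\gamma\in\Gamma_e}\chi\big(|\gamma(0)|^2/r^2\big),\qquad\text{and put}\quad \lambda_e=\frac1{N(x,t)}\sum_{\gamma\in\Gamma_e}\delta_\gamma .$$
For $|y|<2r$ and $|s-1|<\varepsilon_0$, lifting the loops at $\pi_e(y)$ gives
\begin{equation}\label{N}
\frac{N(\pi_e(y),ts)}{N(x,t)}=\int\chi\Big(\frac{d^2_{g_e(s)}(y,\gamma y)}{sr^2}\Big)\,d\lambda_e(\gamma).
\end{equation}

\begin{lem}\label{count}
The mass of $\lambda_e$ is at most $C$, and
$$\sqrt t\,|\nabla\log N|+t|\partial_t\log N|\le C,\qquad t^{n/2}u\le CN .$$
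\end{lem}
\Pf Let $m(\rho)$ be the cardinality of $\pi_e^{-1}(x)\cap B_\rho$, and let $V(\rho)$ be the volume of the $\rho$-ball about $x$ in $g(t)/t$. By lifting minimal geodesics, one sees that each point of this ball has at least $m(\rho)$ preimages in $B_{2\rho}$ and at most $m(2\rho)$ preimages in $B_\rho$. Hence $m(\rho)V(\rho)\le C\rho^n$ and $m(2\rho)V(\rho)\ge\rho^n/C$ for $\rho\le20r$. By volume comparison, the numbers $m(r)\le N\le m(20r)$ are all comparable to $1/V(r)$. This bounds the mass. Differentiating (\ref{N}) then bounds the derivatives of $\log N$.

Applying the parabolic Harnack inequality in a chain of charts $\pi_e$, we obtain
\begin{equation}\label{harnack}
u(y,bt)\le C(a,b,L)\,u(z,at)\quad\text{if }0<a<b\text{ and }d_{g(t)}(y,z)\le L\sqrt t ,
\end{equation}
with a constant which is locally uniform in $(a,b)$. Take $y=x$, $b=1$, $a=\frac12$ and integrate over $z$ in the ball of radius $r\sqrt t$. This gives $t^{n/2}V(r)u(x,t)\le C$.\qed

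\begin{lem}\label{tight}
For each $\delta>0$ there is $\Lambda$ such that, for every $t$, we have $\sup|f_e|\le\Lambda$ for all $x$ outside a set of $\nu_t$-measure at most $\delta$.
\end{lem}
\Pf By (\ref{harnack}), it suffices to bound $u(x,t/4)/u(x,t)$ and $u(x,t)/u(x,3t)$ from above. The $\nu_t$-integral of the first ratio is $\int u(\cdot,t/4)\,dq_t\le C$, so Markov's inequality applies.

For the second ratio, use the heat kernel to write
$$u(x,t)=\int K(y,4t;x,t)\,u(y,4t)\,dq_{4t}(y)=u_1(x)+u_2(x),$$
where $u_1$ is the contribution of $d_{g(t)}(x,y)\le L\sqrt t$. The curvature bound and the Laplacian comparison give
$$\int K\,dq_{4t}(y)\le C,\qquad \int d_{g(t)}(x,y)\,K\,dq_t(x)\le C\sqrt t .$$
Hence $\nu_t\{u_2>u/2\}\le2\int u_2\,dq_t\le C/L$. Elsewhere, $u\le2u_1\le C(L)u(x,3t)$ by (\ref{harnack}).\qed

\noindent{\bf Definition 4} The {\it state} of a frame $e$ is $\omega_e=(g_e,f_e,\lambda_e)$. Choose $\log t$ uniformly in $[0,\log T]$, then $x$ according to $\nu_t$, and then a frame $e$ at $(x,t)$ uniformly. We denote the distribution of $\omega_e$ by $\PP_T$ and the expectation by $\E_T$.\\

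Quantities under an expectation are computed from the state at $(y,s)=(0,1)$. Thus $\tr S$ stands for $t(R+\Delta f)$, and $\partial_f\log N$ is computed from the right hand side of (\ref{N}).

\begin{prop}\label{averages}
For $T\ge2$ we have $\E_T[|\nabla f|^2+|S|^2]\le C$, and
$$\E_T\big[\tr S+2|S|^2\big]\le\frac C{\log T},\qquad \E_T\Big[\tr S+\frac n2-\partial_f\log N\Big]\le\frac C{\log T}.$$
\end{prop}
\Pf Put $F(t)=\int\tr S\,d\nu_t=\int(R+|\nabla f|^2)d\nu_t$. By [P, Section 1],
$$F'=2\int|S|^2d\nu_t\ge\frac2nF^2 .$$
Since $F$ exists for all time, $F\le0$. As $tR$ is bounded, so are $tF$ and $t\int|\nabla f|^2d\nu_t$. Integrating $t(tF)'=tF+2t^2\int|S|^2d\nu_t$ against $dt/t$ proves the first two assertions.

By Lemma \ref{count}, the function $\mathcal N(t)=\int\log(t^{n/2}u/N)\,d\nu_t$ is bounded from above. Since $\partial_t(d\nu_t)=-\Delta u\,dq_t$, we have
$$t\mathcal N'=tF+\frac n2-t\int\partial_f\log N\,d\nu_t .$$
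Integration against $dt/t$ proves the last assertion.\qed

\section{Basic Properties of Blow-Down Limits II}

We use the $C^\infty_{loc}$ topology for $g_e$, $f_e$ and the maps $\gamma$, and the vague topology for measures on $\{|\gamma(0)|<20r\}$. Let $\Omega$ be the closure of the set of states. Its elements are written $\omega=(g,f,\lambda)$ and are again called states. For each of them, the right hand side of (\ref{N}) defines a function $N$ with the derivative bounds of Lemma \ref{count}.

By Lemma \ref{tight} and interior parabolic estimates, the family $\PP_T$ is tight. Hence every sequence $T_j\to\infty$ has a subsequence along which $\PP_{T_j}$ converges weakly to a probability measure $\PP$ on $\Omega$.\\

\noindent{\bf Definition 5} Such a measure $\PP$ is called a {\it blow-down distribution}. Its expectation is denoted by $\E$.\\

We fix one. It is concentrated on limits of states with $t_j\to\infty$, so $g(1)|_{B_r}$ is almost surely a blow-down limit. By Proposition \ref{averages}, the continuous functions $\tr S$ and $\partial_f\log N$ are uniformly integrable. Together with lower semicontinuity this gives $\E[|\nabla f|^2+|S|^2]<\infty$ and
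\begin{equation}\label{two}
\E\big[\tr S+2|S|^2\big]\le0,\qquad \E\Big[\tr S+\frac n2-\partial_f\log N\Big]\le0 .
\end{equation}

\begin{lem}\label{group}
Let $\omega\in\Omega$. Near the identity, the support of $\lambda$ is a local Lie group and $\lambda$ is a nonzero Haar measure on it. Its Lie algebra $\n$ is nilpotent and consists of time independent Killing fields on $B_{10r}$ which preserve $f$.
\end{lem}
\Pf Let $\omega_{e_j}\to\omega$. After passing to a subsequence, the sets $\Gamma_{e_j}$ converge in the Hausdorff sense to a set $G$ of maps preserving $g$ and $f$. By Fukaya's theorem [F, Section 3] (see also [CFG]), such a limit of local fundamental pseudogroups under a curvature bound is a local Lie group with nilpotent Lie algebra. Counting measures are invariant under left multiplication wherever it is defined, and hence so is $\lambda$. Finally $\lambda\{|\gamma(0)|\le2r\}\ge1$ by the normalization. Translating a point of the support to the identity shows that $\lambda$ is nonzero there.\qed

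Next we move the base point. On the space of all frames, let $H_1,\dots,H_n$ be the standard horizontal vector fields. Let $H_0$ be the lift of $t\partial_t$ given by $t\partial_te_i=t\,Ric(e_i)+\frac12e_i$. With respect to the measure $\frac{dt}t\,d\nu_t\,de$, and in terms of the state, their divergences are
\begin{equation}\label{div}
\dv H_i=-\nabla_if\quad(1\le i\le n),\qquad \dv H_0=\Delta_ff .
\end{equation}
Let $\Phi$ be the time one map of $\sum_{i\ge1} a_iH_i$ with $|a|<r$, or of $a_0H_0$ with $|a_0|<\varepsilon_0/4$. Its Jacobian $J$ is the ratio of the densities $u\,dq$ at the new and the old base point. This is a positive continuous function of the state.

By the {\it restriction} of a state we mean the restriction of $g$ and $f$ to $B_r\times\{|s-1|<\varepsilon_0/4\}$, together with that of $\lambda$ to the maps $\gamma|_{B_r}$ with $|\gamma(0)|<r$. The restriction of $\omega_{\Phi e}$ is obtained from $\omega_e$ by changing normal coordinates, rescaling, subtracting a constant from $f$, and dividing $\lambda$ by (\ref{N}). This operation is defined and continuous on all of $\Omega$, and we denote it again by $\Phi$.\\

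\noindent{\bf Definition 6} A {\it local function} is a Borel function of the restricted state which depends only on its germ at the base point and at the identity. It is differentiated by moving the base frame. {\it Local vector fields} are defined through their components.

\begin{prop}\label{parts}
For each nonnegative local function $\phi$ there holds
\begin{equation}\label{transport}
\E[(\phi\circ\Phi)J]=\E[\phi].
\end{equation}
If $V$ is a smooth local vector field with $\E[|V|^2+|\nabla V|]<\infty$, then
\begin{equation}\label{space}
\E[\dv V-\la\nabla f,V\ra]=0 .
\end{equation}
If $\phi$ is a smooth local function which is invariant under rotations of the frame and has bounded first derivatives, then
\begin{equation}\label{time}
\E[\partial_f\phi]=0 .
\end{equation}
Here $\phi$ itself need not be integrable.
\end{prop}
\Pf First let $\phi$ be a bounded continuous function of the restricted state. A change of variables gives (\ref{transport}) for $\E_T$, up to an error $O(1/\log T)$ caused by the ends of the time interval. Let $J_-$ be the Jacobian of $\Phi^{-1}$. In the same way,
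$$\E_T[J;\,J>\Lambda]=\PP_T\{J_-<1/\Lambda\}+O(1/\log T).$$
By Lemma \ref{tight}, this is small for large $\Lambda$ and $T$. So we can pass to the limit. The two sides of (\ref{transport}) then define the same Borel measure on restricted states, which proves (\ref{transport}) in general.

Let $\Phi_\sigma$ be the flow of $Z=H_i$, $0\le i\le n$, with Jacobian $J_\sigma$. Then
$$\frac d{d\sigma}\big[(\phi\circ\Phi_\sigma)J_\sigma\big]=\big((Z\phi+\phi\dv Z)\circ\Phi_\sigma\big)J_\sigma .$$
By (\ref{transport}) and Fubini's theorem, $\E[Z\phi+\phi\dv Z]=0$ whenever $\phi$, $Z\phi$ and $\phi\dv Z$ are integrable. In view of (\ref{div}), this yields (\ref{space}).

If $\phi$ in the last assertion is bounded, we also obtain $\E[\partial_s\phi+\phi\Delta_ff]=0$. Subtracting (\ref{space}) with $V=\phi\nabla f$ gives (\ref{time}). For unbounded $\phi$, apply this to $\Lambda\tanh(\phi/\Lambda)$ and let $\Lambda\to\infty$.\qed

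By (\ref{transport}) and Fubini's theorem, a local property holds almost surely at the origin if and only if it holds almost surely at almost every point of $B_r$. In particular, the origin is almost surely regular for $\n$, by Lemma \ref{regular}.

We now compare $N$ with the weighted orbit volume. For a state, let $v$, $D$ and $Q$ be defined from $\n$ and the normalized metrics $g(s)/s$. By Lemma \ref{first} and Proposition \ref{bochner}, we have at regular points and at $s=1$
\begin{equation}\label{veq}
\partial_fv=-\la S,D\ra-\tfrac12\tr D,\qquad \Delta_fv=Q-\la S,D\ra .
\end{equation}
To deal with singular orbits, we also use the norm $\|\xi\|^2=s^{-1}|\xi|^2_{g(s)}+|\nabla\xi|^2_{g(s)}$ on $\n$, which is positive definite at every point. Let $w_j^*$ and $v^*$ be defined as in (\ref{defv}) with this norm.

\begin{lem}\label{compare}
{\rm(i)} The derivatives of $v^*$ of first and second order are bounded local functions.

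{\rm(ii)} The difference $v-v^*$ is a local function with values in $[-\infty,0]$. Its derivatives of first and second order are bounded on each set $\{v-v^*\ge-\Lambda\}$.

{\rm(iii)} There is a finite, rotation invariant local function $\psi$ whose derivatives in space and time equal those of $\log N+v^*$.
\end{lem}
\Pf We first comment on measurability. Through 1-jets at the origin, $\n$ is the tangent space of $\operatorname{supp}\lambda$ at the identity. It is a limit of rescalings of this support, hence a Borel function of the state. Its bracket is determined by the curvature at the origin, and the filtration is a semialgebraic function of the bracket.

For a Killing field, $\nabla^2\xi=Rm*\xi$ and $\partial_s\nabla\xi=\nabla Ric*\xi$. Thus the pair $(\xi,\nabla\xi)$, and each exterior product of such pairs, satisfies a linear first order system whose coefficients are bounded with all their derivatives. So $\log w_j^*$ and $(w_j/w_j^*)^2$ have bounded derivatives. Moreover $w_j\le w_j^*$, only finitely many weights occur, and a change of adapted basis adds the same constant to $v$ and $v^*$. This proves (i) and (ii).

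For (iii), let $\vartheta\in(0,\infty)$ be the density of $\lambda$ at the identity with respect to the volume element of $(\n,\|\cdot\|)$. When the base point moves, $\lambda$ is divided by $N$, and the volume element changes in proportion to $w_k^*$. Hence the local function $-\log\vartheta$ has the same derivatives as $\log N+\log w^*_k$. (For $k=0$, put $w_0^*=1$.)

It remains to turn $b=v^*-\log w_k^*$ into a local function. For each isomorphism class of nilpotent Lie algebras, select one set of structure constants belonging to an adapted basis. By semialgebraic choice, this can be done in a Borel way. Compute $b$ with an adapted basis having the selected constants. Two such bases differ by an automorphism $\alpha$, and the resulting values of $b$ differ by $\sum_a(a-1)\log|\det\alpha_a|$. This is zero by (\ref{character}). Thus $b$ is well defined, and $\psi=b-\log\vartheta$ has the required properties.\qed

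\section{The Asymptotic Solitons}

\begin{theo}\label{main}
Let $g(t)$ be a Type III Ricci flow on a closed connected manifold, and let $\PP$ be any of its blow-down distributions. Then for $\PP$-almost every state, all points of $B_r$ are regular and the equations (\ref{equality}) hold on $B_r$ at time $1$. In particular, almost every blow-down limit is an expanding soliton.
\end{theo}
\Pf Let $\theta_\Lambda$ be a smooth convex function which is constant on $(-\infty,-\Lambda-1]$ and has derivative $1$ on $[-\Lambda,\infty)$. By Lemma \ref{compare}, $\theta_\Lambda(v-v^*)$ is a smooth local function with bounded first and second derivatives. We abbreviate $\theta'=\theta_\Lambda'(v-v^*)$. As $\Lambda\to\infty$, we have $\theta'\to1$ almost surely.

Applying (\ref{time}) to $\psi$ and to $\theta_\Lambda(v-v^*)$, we get
$$\E[\partial_f\log N]=-\E[\partial_fv^*],\qquad \E[\theta'(\partial_fv-\partial_fv^*)]=0 .$$
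By (\ref{veq}), $\partial_fv$ is integrable. Hence dominated convergence gives
\begin{equation}\label{drift}
\E[\partial_f\log N]=-\E[\partial_fv]=\E\big[\la S,D\ra+\tfrac12\tr D\big].
\end{equation}

Next we apply (\ref{space}) to the gradient of $v^*+\theta_\Lambda(v-v^*)$. By convexity and (\ref{veq}),
$$0\ge\E\big[\theta'(Q-\la S,D\ra)+(1-\theta')\Delta_fv^*\big].$$
Here $|\Delta_fv^*|\le C(1+|\nabla f|)$ and $Q\ge0$. Letting $\Lambda\to\infty$ and using Fatou's lemma, we obtain
\begin{equation}\label{positive}
\E[Q]\le\E\la S,D\ra .
\end{equation}

Now add the two inequalities (\ref{two}) and insert (\ref{drift}):
$$\E\Big[2|S|^2+2\tr S+\frac{n-\tr D}2-\la S,D\ra\Big]\le0 .$$
On the other hand, $|D|^2=\tr D$ implies
$$2\Big|S+\frac{g-D}2\Big|^2=2|S|^2+2\tr S+\frac{n-\tr D}2-2\la S,D\ra .$$
Combining these two formulas with (\ref{positive}), we find
$$\E\Big[\,2\Big|Ric+\nabla^2f+\frac{g-D}2\Big|^2+Q\Big]\le0 .$$
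So (\ref{equality}) holds almost surely at the origin. By the remark after Proposition \ref{parts}, it holds almost surely at almost every point of $B_r$, and then on the whole regular set by continuity. Theorem \ref{rigidity} completes the proof.\qed

Flat metrics also satisfy (\ref{soliton}) locally. We next determine when they can occur.

\begin{theo}\label{nonflat}
Let $g(t)$ be a Type III Ricci flow on a closed connected manifold $M$. If $M$ is not diffeomorphic to an infranilmanifold, then the solitons in Theorem \ref{main} are almost surely nonflat. If $M$ is not diffeomorphic to a flat manifold, then they are nonflat with positive probability. In particular, $g(t)$ then has a nonflat expanding soliton as a blow-down limit.
\end{theo}
\Pf Let $\mathcal F$ be the set of states for which $g(1)$ is flat near the origin. By analyticity, this property is unchanged when the base point moves in space. Apply (\ref{space}) to $V=1_{\mathcal F}\nabla f$. By Theorem \ref{main} and (\ref{trace}),
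$$\E[1_{\mathcal F}|\nabla f|^2]=\E[1_{\mathcal F}\Delta f]=\tfrac12\E[1_{\mathcal F}(\tr D-n)]\le0 .$$
Hence $\tr D=k=n$ almost surely on $\mathcal F$, and the orbit of the origin contains a ball $B_\rho$.

Suppose that $\omega_{e_j}$ converges to such a state. Then $\pi_{e_j}^{-1}(x_j)$ becomes dense in $B_\rho$. So the $\rho/2$-ball about $x_j$ in $g(t_j)/t_j$ lies within distance $o(1)$ of $x_j$. Since $M$ is connected, the diameter of $g(t_j)/t_j$ tends to zero. Its curvature then tends to zero on all of $M$. By the theorem of Gromov and Ruh on almost flat manifolds [G], [R], $M$ is an infranilmanifold. This proves the first assertion.

Now assume $\PP(\mathcal F)=1$, where $\PP=\lim\PP_{T_j}$. Given $\varepsilon>0$, consider the states of frames at times with $t\max_M|Rm|\ge\varepsilon$. By the preceding paragraph, their closure has $\PP$-measure zero. By weak convergence, these times make up a fraction $o(1)$ of $[1,T_j]$ for the measure $dt/t$. Together with the Type III bound this gives
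$$\int_1^{T_j}\max_M|Ric|\,dt=o(\log T_j).$$
Thus $g(T_j)$ and $g(1)$ are $T_j^{o(1)}$-bi-Lipschitz.

In the universal cover, a $g(T_j)$-ball of radius $\sqrt{T_j}$ has volume at most $CT_j^{n/2}$. Hence a $g(1)$-ball of radius $T_j^{1/2-o(1)}$ has volume at most $T_j^{n/2+o(1)}$. So $\pi_1(M)$ has growth degree at most $n$. By Bass' formula [Bs], a lattice in a nonabelian simply connected nilpotent Lie group of dimension $n$ has growth degree larger than $n$. Therefore $M$ is diffeomorphic to a flat manifold.\qed

A set $I\subset[1,\infty)$ has {\it logarithmic density one} if $\int_{I\cap[1,T]}dt/t=(1+o(1))\log T$.

\begin{theo}\label{diameter}
Let $g(t)$ be a Type III Ricci flow on a closed connected manifold $M^n$ with $\operatorname{diam}(M,g(t))=O(\sqrt t)$. Then there is a set $I$ of logarithmic density one such that every blow-down limit with $t_j\in I$ and arbitrary $x_j\in M$ is an expanding soliton. Its Ricci eigenvalues are the constants
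\begin{equation}\label{list}
\frac{d_1-1}2,\ \dots,\ \frac{d_k-1}2,\ -\frac12,\ \dots,\ -\frac12 ,
\end{equation}
where $d_1,\dots,d_k$ are the weights of a nilpotent Lie algebra of dimension $k\le n$.
\end{theo}
\Pf By (\ref{harnack}), $\max u(\cdot,t)\le C\min u(\cdot,t/2)$ for $t\ge1$. The total mass is one, and the volumes at the times $t/2$, $t$ and $2t$ are comparable. Hence $\hat f=f-\log\operatorname{Vol}(M,g(t))$ is bounded. By interior estimates, so are all derivatives of $f_e$ on $B_r$.

We claim that $\nabla f=0$ almost surely, for every blow-down distribution. Put $\phi=\Delta_ff$. The contracted Bianchi identity gives
$$\dv S-S(\nabla f)=\tfrac12\nabla(\tr S+\phi).$$
We insert $S=\frac12(D-g)$ and use $\dv D=-\nabla v$ and $D(\nabla f)=0$. This yields $\nabla\phi=\nabla f-\nabla v$. By (\ref{veq}) and (\ref{trace}) we have $\Delta_fv=0$, and hence $\Delta_f\phi=\phi$. Now (\ref{space}) with $V=\phi\nabla\phi$ gives $\E[\phi^2+|\nabla\phi|^2]=0$. On $M$ we have
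$$t\int|\nabla f|^2d\nu_t=-t\int\hat f\,\Delta_ff\,d\nu_t\le Ct\int|\Delta_ff|\,d\nu_t .$$
Averaging and passing to the limit, we get $\E|\nabla f|^2\le C\,\E|\phi|=0$, as claimed.

Let $\mathcal S$ be the set of metrics on $B_r$ which have constant Ricci eigenvalues of the form (\ref{list}) and carry a vector field $Y$ with
$$L_Yg=2g+4Ric,\qquad Y(0)=0,\qquad\nabla Y(0)=g+2Ric .$$
This set is closed in $C^\infty_{loc}$. Indeed, there are only finitely many lists (\ref{list}), and $(Y,\nabla Y)$ solves a linear ODE along curves from the origin, with coefficients determined by the metric. By the claim and Theorems \ref{main} and \ref{rigidity}, we have $g(1)|_{B_r}\in\mathcal S$ almost surely for every blow-down distribution.

Let $\rho(e)$ be the distance from $g_e(1)|_{B_r}$ to $\mathcal S$ in a bounded metric for the $C^\infty_{loc}$ topology. It follows that $\E_T[\rho]\to0$. The function $\rho$ is equicontinuous on the frame bundles of the metrics $g(t)/t$. Moreover, a ball of fixed radius in these bundles has $d\nu_t\,de$-measure bounded from below, by volume comparison, the diameter bound and the bound on $\hat f$. Hence for each $\varepsilon>0$, the times at which $\max_e\rho(e)>\varepsilon$ have logarithmic density zero. A diagonal argument yields a set $I$ of logarithmic density one along which $\max_e\rho(e)\to0$.\qed

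For $n=3$, the abelian algebras have all weights equal to $1$, and the Heisenberg algebra has the weights $(\frac43,\frac23,\frac23)$. The five lists (\ref{list}) are then those of the solitons on $H^3$, $H^2\times\R$, $Sol$, $\R^3$ and $Nil$, in agreement with [L2].

\end{document}
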